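\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\parskip \smallskipamount

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wcL}{\widetilde{\mathcal{L}}}
\newcommand{\wB}{\widetilde{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lgam}{\underline{\gamma}}
\newcommand{\rgam}{\overline{\gamma}}
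\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[]{Reconstructing the directed landscape and its dual from a single geodesic tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tree of semi-infinite geodesics in a fixed direction of the directed landscape is interlaced with a dual tree of interfaces. Bhatia \cite{Bha23} constructed, as a subsequential limit, a second landscape whose geodesic tree is this dual tree, and conjectured that the two landscapes determine each other. We prove this conjecture, show that the duality coupling is unique, and give an explicit formula for the dual landscape. The main step is to show that the shape of one geodesic tree determines the whole landscape, which answers a question of Rahman and Vir\'ag \cite{RV24}. The reconstruction is local, and it holds simultaneously for all solutions of the KPZ fixed point driven by the landscape: in any open set, the geodesic tree of any one solution, or alternatively its spatial increments, determines the length of every path in that set.
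\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
In planar random geometry, geodesics heading to a common target merge, and so form a tree which occupies a very small part of the space. It is natural to ask how much of the geometry such a tree remembers. In lattice models such as exponential last passage percolation (LPP), the tree records one binary choice at each vertex, whereas the environment has a real weight there. The aim of this paper is to show that nothing is lost in the scaling limit, and to use this to identify the duality of the directed landscape.

The directed landscape $\cL$, constructed in \cite{DOV22}, is a random continuous function on $\RR^4_\uparrow=\{(x,s;y,t):s<t\}$ which satisfies $\cL(x,s;y,t)=\max_z\{\cL(x,s;z,r)+\cL(z,r;y,t)\}$ for $s<r<t$. A path is a continuous function $\pi\colon[s,t]\to\RR$, which we identify with its graph $\{(\pi(r),r)\}$, so that time runs upwards. Its length is
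\[
 \ell(\pi)=\inf_{s=t_0<\dots<t_k=t}\ \sum_{i=1}^k\cL(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i),
\]
and it is a geodesic if $\ell(\pi)=\cL(\pi(s),s;\pi(t),t)$. For a fixed $\theta\in\RR$, every point $p$ has a downward semi-infinite geodesic $\Gamma^\theta_p$ with $\Gamma_p^\theta(t)/t\to\theta$, and all these geodesics coalesce \cite{RV21,BSS24}. The union of their interiors is the geodesic tree $\cT^\theta_\downarrow$. An upward semi-infinite path whose interior avoids $\cT^\theta_\downarrow$ is called an interface, and the union of the interiors of the interfaces is the interface portrait $\cI^\theta_\uparrow$. The sets $\cT^\theta_\uparrow$ and $\cI^\theta_\downarrow$ are defined by reversing time.

Starting from the duality of exponential LPP \cite{Pim16}, Bhatia \cite[Theorem 3]{Bha23} showed that for each fixed $\theta$ there is a coupling $(\cL,\wcL)$ of two directed landscapes in which, almost surely,
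\begin{equation}
 \label{eq:duality}
 \cI^\theta_\uparrow(\cL)=\cT^\theta_\uparrow(\wcL),\qquad \cT^\theta_\downarrow(\cL)=\cI^\theta_\downarrow(\wcL).
\end{equation}
The coupling is obtained by compactness, and whether $\cL$ and $\wcL$ determine each other was left open there. By \eqref{eq:duality}, this would follow if a single tree determined the landscape. Dauvergne \cite{Dau21} showed that the shapes of all geodesics determine $\cL$. Rahman and Vir\'ag \cite{RV24} showed that it is enough to know the trees along two sequences of directions tending to $\pm\infty$, and asked whether one tree suffices. Bhatia has announced (see \cite[Section 1.2]{BB23} and \cite{Bha24}) that one tree \emph{together with the lengths of its branches} determines $\cL$; we are not aware of a written proof.

We show that the bare tree suffices. Moreover, any open piece of the tree determines the corresponding piece of the landscape, and the same is true of the tree, or the height function, of an arbitrary solution of the KPZ fixed point. We then express $\wcL$ explicitly in terms of $\cL$.

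The reconstruction has three steps. First, a martingale argument recovers the spatial increments of the height function from the displacements of the branches of the tree. It rests on an identity for the mean location of a maximiser, of the kind found in \cite{Pim14}. Second, we cut time into slabs of width $\eps$ and resample the landscape in each slab, keeping these increments fixed in a window. One slab changes a passage time by about $\eps^{1/3}$, and it does so only if a certain difference of two solutions is non-constant near the geodesic. We bound the probability of this by roughly $\eps^{1/2}$, so the total mean square change is at most about $\eps^{-1}\eps^{2/3}\eps^{1/2}=\eps^{1/6}$. These two steps deal with countably many solutions. Third, we pass to all solutions by showing that their shocks are removable.

Several ideas come from earlier work. The announced programme in \cite{BB23} also aims to show that a conditional variance vanishes, using a decomposition along a Peano curve, the rarity of stars on geodesics \cite{Bha22}, and the removability of an interface \cite{Bha24}. Exchanging thin time slabs one at a time, and controlling the error through the stationary horizon, is the method by which Dauvergne and Zhang \cite{DZ24} characterised the law of $\cL$; we run it for two coupled copies. Our use of $3$-stars in the third step resembles an argument in \cite[Section 3]{RV24}. Finally, the formula for $\wcL$ comes from the isometry property of Pitman transforms \cite{DOV22}, whose relation to Busemann functions is developed in \cite{DV24}.

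\section{Main results}
\label{sec:results}
\subsection{One tree determines the landscape locally}
A \emph{solution} for $\cL$ is a continuous function $h\colon\RR\times J\to\RR$, where $J$ is an open interval, such that
\begin{equation}
 \label{eq:solution}
 h(y,t)=\sup_{x\in\RR}\{h(x,s)+\cL(x,s;y,t)\}\qquad\text{for all $y\in\RR$ and all $s<t$ in $J$}.
\end{equation}
An \emph{$h$-geodesic} is a path $\gamma\colon[s,t]\to\RR$, with $[s,t]\subseteq J$, for which $\ell(\gamma)=h(\gamma(t),t)-h(\gamma(s),s)$. We write $\cT(h)$ for the union of the interiors of all $h$-geodesics.

For example, $\cL(p;\cdot)$ is a solution at times later than that of $p$, and so is the KPZ fixed point driven by $\cL$ from any initial condition. If the downward geodesics in direction $\theta$ coalesce, the Busemann function is defined by $\cB^\theta(q)=\cL(z;q)-\cL(z;\0)$ for $z$ far down on $\Gamma^\theta_q\cap\Gamma^\theta_\0$. It is a solution on $\RR^2$ \cite[Theorem 5.1]{BSS24}, and $\cT(\cB^\theta)=\cT^\theta_\downarrow$. The two Busemann functions of an exceptional direction are solutions as well.

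\begin{theorem}
 \label{thm:main}
 There is a Borel set $\Omega_0$ of continuous functions on $\RR^4_\uparrow$, containing the directed landscape almost surely, with the following property. Let $\cL,\cL'\in\Omega_0$, with length functionals $\ell,\ell'$. Let $h,h'$ be any solutions for $\cL,\cL'$ respectively, and let $U\subseteq\RR^2$ be any open set on which both are defined. Then the following are equivalent.
 \begin{enumerate}
 \item[(a)] $\cT(h)\cap U=\cT(h')\cap U$.
 \item[(b)] $h-h'$ is constant on every horizontal segment contained in $U$.
 \item[(c)] $h-h'$ is locally constant on $U$, and $\ell(\pi)=\ell'(\pi)$ for every path $\pi$ contained in $U$.
 \end{enumerate}
\end{theorem}

The exceptional null set does not depend on the solution or on $U$. Thus the direction of the tree, or the initial condition, may depend on the whole landscape and need not be known. Since $\cL(p;q)$ is the largest length of a path from $p$ to $q$, we obtain the following.

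\begin{corollary}
 \label{cor:meas}
 For each fixed $\theta$, the landscape $\cL$ is almost surely a measurable function of the tree $\cT^\theta_\downarrow$, encoded by the paths $(\Gamma^\theta_p)_{p\in\QQ^2}$. Further, if $J$ is a fixed open interval and $h$ is any random solution on $\RR\times J$, then the restriction of $\cL$ to times in $J$ is almost surely a measurable function of $h$.
\end{corollary}

The first assertion answers the question of \cite{RV24}. We note that the passage from the tree to the increments of $h$ is by a formula (Lemma \ref{lem:slope}), whereas the passage from increments to lengths uses conditional distributions and is not explicit.

\subsection{The duality is unique and explicit}
For $x_1\le x_2$, let $\cL_2(x_1,x_2,s;y,t)$ be the supremum of $\ell(\pi_1)+\ell(\pi_2)$ over paths $\pi_i$ from $(x_i,s)$ to $(y,t)$ with disjoint interiors. This is a value of the extended landscape of \cite{DZ21}. For a fixed $\theta$, put $h=\cB^\theta$ and define
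\begin{equation}
 \label{eq:formula}
 \cD^\theta\cL(x,s;y,t)=\max_{x_1\le x\le x_2}\big\{h(x_1,s)+h(x_2,s)+\cL_2(x_1,x_2,s;y,t)\big\}-h(x,s)-h(y,t).
\end{equation}
Let $\cR$ be the half-turn, $\cR\cL(x,s;y,t)=\cL(-y,-t;-x,-s)$.

\begin{theorem}
 \label{thm:dual}
 Fix $\theta\in\RR$. Then $\cD^\theta\cL$ is a directed landscape, and $\cR\cD^\theta\cR\cD^\theta\cL=\cL$ almost surely. In any coupling $(\cL,\wcL)$ of two directed landscapes, each of the two equalities in \eqref{eq:duality} holds almost surely if and only if $\wcL=\cD^\theta\cL$ almost surely.
\end{theorem}

In particular, the coupling of \cite[Theorem 3]{Bha23} is unique, and in it each landscape is a measurable function of the other.

\paragraph{\textbf{Notational comments}}
We write $\0=(0,0)$ and $I_r=[-r,r]$. The interior of a path is its graph without its endpoints. Brownian motions are two-sided and, except in Section \ref{sec:dual}, have diffusivity $2$. For a function $f$ of one variable and functions $\xi,\xi'$ of two variables, we put
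\[
 f\diamond\xi(y)=\sup_x\{f(x)+\xi(x,y)\},\qquad \xi\diamond\xi'(x,y)=\sup_z\{\xi(x,z)+\xi'(z,y)\},
\]
where the first supremum is over the domain of $f$. The constants $C,c>0$ may change from line to line.

\section{Lengths, solutions and their geodesics}
\label{sec:prelim}
\subsection{Required results from the literature}
We freely use the following basic properties of $\cL$ from \cite[Sections 9, 10]{DOV22}. Its restrictions to disjoint time intervals are independent. Its law is invariant under translations, under the reflection $x\mapsto-x$, under $\cR$, under $1:2:3$ scaling, and under the skew map
\[
 \cL\mapsto\cL(x+vs,s;y+vt,t)+v^2(t-s)+2v(y-x).
\]
It satisfies the quadrangle inequality: for $y\le y'$, the difference $\cL(x,s;y',t)-\cL(x,s;y,t)$ is non-decreasing in $x$.

\begin{proposition}[{\cite[Corollary 10.7, Proposition 10.5]{DOV22}}]
 \label{prop:shape}
 There is a random $\Lambda$ with $\PP(\Lambda>m)\le Ce^{-cm^{3/2}}$ such that, for all $u=(x,s;y,t)\in\RR^4_\uparrow$,
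 \begin{equation}
 \label{eq:shape}
 \Big|\cL(u)+\frac{(x-y)^2}{t-s}\Big|\le\Lambda\,(t-s)^{1/3}\log^2\Big(\frac{2(\|u\|+2)}{(t-s)\wedge1}\Big).
 \end{equation}
 Further, the H\"older $1/3$ constant of $\cL(x,0;y,1)+(x-y)^2$ on $[0,1]^2$ has finite moments of all orders.
\end{proposition}

\begin{proposition}[{\cite[Theorem 1.1, Corollary 1.2]{CHH23}}]
 \label{prop:airy}
 The law of the increments on $[-1,1]$ of the stationary process $x\mapsto\cL(x,0;0,1)+x^2$ has a density with respect to that of Brownian motion, and this density lies in $L^p$ for every $p<\infty$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 2.1]{BSS24}; see also \cite[Section 2.3]{DZ24}}]
 \label{prop:horizon}
 Let $g,B$ be Brownian motions with drifts $0$ and $\lambda>0$, with $g,B,\cL$ independent, and put $b(x)=g(x)+\max_{y\le x}(B(y)-g(y))$. Then $b-b(0)$ is a Brownian motion with drift $\lambda$. For $t>0$ and $\xi=\cL(\cdot,0;\cdot,t)$, the increments of the pair $(g\diamond\xi,b\diamond\xi)$ have the same joint law as those of $(g,b)$.
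\end{proposition}

\begin{proposition}
 \label{prop:geod}
 Almost surely, geodesics exist between all ordered pairs of points, and the following hold.
 \begin{enumerate}
 \item \cite[Theorem 1]{Bha23} A closed segment of the interior of a geodesic is the unique geodesic between its endpoints.
 \item \cite[Lemma 3.1]{DSV22} A sequence of geodesics whose endpoints converge in $\RR^4_\uparrow$ has a subsequence converging uniformly to a geodesic.
 \item \cite[Lemma 25]{Bha23} For all rational $M>0$ and $s<s'<t'<t$, the geodesics from $I_M\times\{s\}$ to $I_M\times\{t\}$ have only finitely many restrictions to $[s',t']$.
 \item \cite[Lemma 5.5]{Dau23} No interior point of a geodesic is the common upper endpoint of three geodesics which are otherwise pairwise disjoint.
 \end{enumerate}
\end{proposition}

The results on prelimiting models are stated where they are used.

\subsection{Basic properties of lengths and solutions}
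In this subsection, $\cL$ is any sample which satisfies \eqref{eq:shape} and Proposition \ref{prop:geod}. Refining a partition can only decrease the sum defining $\ell$, so $\ell$ is additive under concatenation.

\begin{lemma}
 \label{lem:length}
 Let $\pi\colon[s,t]\to\RR$ be a path.
 \begin{enumerate}
 \item As $s'\downarrow s$ and $t'\uparrow t$, we have $\ell(\pi|_{[s',t']})\to\ell(\pi)$. As $\delta\to0$, the sum of $\cL(\pi(r),r;\pi(r+\delta),r+\delta)$ over $r\in\delta\ZZ\cap[s,t-\delta]$ also tends to $\ell(\pi)$.
 \item If $\ell(\pi)>-\infty$, then $\pi$ is H\"older $1/2$.
 \item If $\pi$ is a geodesic with endpoints in a compact set $K$, then it stays within $C_K(t-s)^{1/2}$ of the straight segment joining them.
 \end{enumerate}
\end{lemma}
\begin{proof}
 On bounded sets, \eqref{eq:shape} gives $\cL(x,r;y,r')\le-(x-y)^2/(r'-r)+C(r'-r)^{1/4}$. Partitions into three intervals now give (2). In (1), this bound shows that the two omitted end pieces contribute at most $o(1)$, so both lower limits are at least $\ell(\pi)$. The sum for a given partition depends continuously on its points, so both upper limits are at most $\ell(\pi)$. For (3), suppose that $\pi$ is at distance $D$ from the segment at time $r$. Splitting $\pi$ at $r$ increases the total parabolic term by at least $4D^2/(t-s)$, so this quantity is at most the sum of three error terms from \eqref{eq:shape}.
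\end{proof}

\begin{lemma}
 \label{lem:local}
 Let $h$ be a solution on $\RR\times J$, let $K\subseteq\RR\times J$ be compact, and let $s_0\in J$. Uniformly over $(y,t)\in K$ and $s\in[s_0,t)$, the expression maximised in \eqref{eq:solution} tends to $-\infty$ as $|x|\to\infty$. Its maximisers satisfy $|x-y|\le C(t-s)^{1/2}$, and $|x-y|=o((t-s)^{1/2})$ uniformly as $t-s\to0$.
\end{lemma}
\begin{proof}
 Choose $T\in J$ larger than all times in $K$. Then
 \[
 h(x,s)\le h(0,T)-\cL(x,s;0,T)\le x^2/(T-s)+C(1+|x|).
 \]
 Since $(t-s)/(T-s)$ is bounded away from $1$, the first claim follows from \eqref{eq:shape}. The maximisers are therefore bounded, and they satisfy $(x-y)^2/(t-s)\le h(x,s)-h(y,t)+C(t-s)^{1/4}$. The right side is bounded. Hence $x-y\to0$ as $t-s\to0$, and then the right side tends to $0$ by continuity.
\end{proof}

We say that an $h$-geodesic is \emph{from} $q$ if $q$ is its upper endpoint. The following facts are immediate from the inequality $\cL(p;q)\le h(q)-h(p)$. Every $h$-geodesic is a geodesic, and segments and concatenations of $h$-geodesics are $h$-geodesics. A point $x$ is a maximiser in \eqref{eq:solution} if and only if some, equivalently every, geodesic between $(x,s)$ and $(y,t)$ is an $h$-geodesic. In particular, $h$-geodesics can always be continued downwards within $J$.

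The pointwise maximum and minimum of two $h$-geodesics on the same time interval are again $h$-geodesics. By Proposition \ref{prop:geod}(2), there are therefore a left-most and a right-most $h$-geodesic from each $q$. We denote them by $\lgam_q$ and $\rgam_q$. They are monotone in the space coordinate of $q$.

\begin{lemma}
 \label{lem:compact}
 Let $s<t$ be in $J$, let $q_n\to q=(y,t)$, and let $\gamma_n$ be $h$-geodesics from $q_n$ down to time $s$. Then there are an $h$-geodesic $\gamma$ from $q$ and a subsequence along which, for every $r\in[s,t)$, we eventually have $\gamma_n=\gamma$ on $[s,r]$.
\end{lemma}
\begin{proof}
 Continue the $\gamma_n$ to a time $s_0<s$. They stay bounded by Lemma \ref{lem:local}. Now apply parts (2) and (3) of Proposition \ref{prop:geod}.
\end{proof}

\section{Reconstruction from the tree of a point}
\label{sec:point}
This section contains the probabilistic part of the proof of Theorem \ref{thm:main}. It concerns the countably many solutions $\cL(p;\cdot)$ with $p\in\QQ^2$.

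\subsection{The tree determines the spatial increments}
\begin{lemma}
 \label{lem:slope}
 Fix $p\in\RR^2$ and a rectangle $[a,b]\times[s,t]$ lying strictly later than $p$. Let $h=\cL(p;\cdot)$, $\eps=(t-s)/n$ and $t_i=s+i\eps$. Then, in probability as $n\to\infty$,
 \begin{equation}
 \label{eq:slope}
 2\sum_{i=1}^n\int_a^b\big(\rgam_{(y,t_i)}(t_{i-1})-y\big)\,dy\longrightarrow\int_s^t\big(h(b,r)-h(a,r)\big)\,dr.
 \end{equation}
\end{lemma}
\begin{proof}
 Let $\cF_i$ be generated by the landscape up to time $t_i$. Let $\psi_i(y)$ be the maximum of $h(x,t_{i-1})+\cL(x,t_{i-1};y,t_i)$ over $x\in[a-1,b+1]$, and let $X_i(y)$ be the largest maximiser. Put
 \[
 M_i=\eps\big(\psi_i(b)-\psi_i(a)\big)-2\int_a^b(X_i(y)-y)\,dy.
 \]
 We claim that $\EE[M_i\mid\cF_{i-1}]=0$. By skew invariance, the law of the process $A_y(x)=\cL(x,t_{i-1};y,t_i)+(x-y)^2/\eps$ does not depend on $y$. Hence, given $\cF_{i-1}$ and for each $y$, the pair $(\psi_i(y),X_i(y))$ has the law of the maximum $G(y)$ and the largest maximiser $X(y)$ of
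 \[
 x\mapsto h(x,t_{i-1})+A_0(x)-(x-y)^2/\eps,\qquad x\in[a-1,b+1].
 \]
 The function $G(y)+y^2/\eps$ is convex, with right derivative $2X(y)/\eps$. Thus $\eps(G(b)-G(a))=2\int_a^b(X(y)-y)\,dy$, and the claim follows by Fubini's theorem.

 By Lemma \ref{lem:local}, almost surely for large $n$, we have $\psi_i(y)=h(y,t_i)$ and $X_i(y)=\rgam_{(y,t_i)}(t_{i-1})$ for all $i$ and all $y\in[a,b]$. By the same lemma, $\sum_iM_i^2\to0$ almost surely. Also, $|M_i|\le C(1+\Lambda)$ by \eqref{eq:shape}. Stop the martingale $\sum_iM_i$ when $\sum_iM_i^2$ first exceeds $1$. By dominated convergence, the stopped martingale tends to $0$ in $L^2$. Hence $\sum_iM_i\to0$ in probability, which gives \eqref{eq:slope}.
\end{proof}

\subsection{The spatial increments determine a passage time}
\label{sec:core}
In this subsection, $R$ is a large parameter, and
\[
 n=\lfloor\exp(R^{1/10})\rfloor,\qquad\eps=1/n,\qquad t_i=i\eps,\qquad w=R\eps^{1/2}.
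\]
We put $\xi_i=\cL(\cdot,t_{i-1};\cdot,t_i)$ and write $\mu$ for the common law of the $\xi_i$. A continuous function $\phi\colon I_R\to\RR$ is \emph{tame} if $|\phi|\le R^{3/2}$. Our goal is the following estimate.

\begin{proposition}
 \label{prop:core}
 For every $m\in\NN$ there is an $R_0$ such that the following holds for $R\ge R_0$. Let $(\cF_i)_{i=0}^n$ be a filtration for which $\xi_i$ is $\cF_i$-measurable and independent of $\cF_{i-1}$. For $0\le i\le n$, let $\phi_i$ be an $\cF_i$-measurable random continuous function on $I_R$. Let $\cE_i$ be the event that $\phi_0,\dots,\phi_i$ are tame and that $\phi_j-\phi_{j-1}\diamond\xi_j$ is constant on $I_{R/2}$ for $1\le j\le i$. Then there is a measurable function $\Phi$ with
 \[
 \PP\big(\cE_n\cap\{|\cL(0,0;0,1)-\Phi(\phi_0,\dots,\phi_n)|>R^{-m}\}\big)\le R^{-m}.
 \]
\end{proposition}

We write $a\lesssim b$ if $a\le n^{o(1)}b$ as $R\to\infty$, uniformly in all other parameters. In particular, $R^C\lesssim1$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$, and an event is negligible if its probability is. All random variables whose second moments we estimate have fourth moments at most polynomial in $n$, by \eqref{eq:shape}. Negligible events can therefore be discarded in these estimates.

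For a sequence $\zeta=(\zeta_1,\dots,\zeta_n)$ of continuous functions on $\RR^2$, put $\zeta_{j,k}=\zeta_{j+1}\diamond\dots\diamond\zeta_k$. We call $\zeta$ \emph{regular} if, for all $0\le j<k\le n$ and all $x,y$,
\begin{equation}
 \label{eq:regular}
 \Big|\zeta_{j,k}(x,y)+\frac{(x-y)^2}{t_k-t_j}\Big|\le R^{1/3}(t_k-t_j)^{1/3}\log^2(e+|x|+|y|).
\end{equation}
We call a continuous $g\colon\RR\to\RR$ regular if $g(0)=0$ and $|g(x)|\le R^{1/3}(1+|x|)$. A Brownian motion is regular outside a negligible event. So is any sequence with law $\mu^{\otimes n}$, because \eqref{eq:shape} implies \eqref{eq:regular} when $\Lambda\le\log n$. We define
\[
 Z_g(\zeta)=g\diamond\zeta_{0,n}(0)=\sup\Big\{g(z_0)+\sum_{i=1}^n\zeta_i(z_{i-1},z_i):z_n=0\Big\},
\]
and we call a maximising sequence $(z_i)$ an optimal chain.

\begin{lemma}
 \label{lem:det}
 Let $\zeta$ and $g$ be regular, and let $R$ be large.
 \begin{enumerate}
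 \item Optimal chains exist and satisfy $|z_i|\le R^{1/2}$ and $|z_i-z_{i-1}|\le w/2$. If $\zeta'$ is regular and differs from $\zeta$ in one coordinate, then $|Z_g(\zeta)-Z_g(\zeta')|\le R\eps^{1/3}$.
 \item If $\phi$ is tame and $y\in I_R$, then every maximiser $x$ for $\phi\diamond\zeta_{j,k}(y)$ has $|x-y|\le2R^{3/4}(t_k-t_j)^{1/2}$.
 \item If $\phi_0,\dots,\phi_k$ are tame and $\phi_j-\phi_{j-1}\diamond\zeta_j$ is constant on $I_{R/2}$ for $1\le j\le k$, then $\phi_k-\phi_0\diamond\zeta_{0,k}$ is constant on $I_{R/4}$.
 \end{enumerate}
\end{lemma}
\begin{proof}
 (1) Existence follows from the parabolic decay in \eqref{eq:regular}. Split an optimal chain at $i-1$ and $i$, and let $M=\max(|z_0|,|z_{i-1}|,|z_i|)$. The parabolic terms of the pieces add up to at least $\max(M^2,(z_i-z_{i-1})^2/\eps)$, and the other terms are at most $CR^{1/3}(1+M)$. Since $Z_g(\zeta)\ge-R^{1/3}$, we get $M\le CR^{1/3}$ and $(z_i-z_{i-1})^2\le CR^{2/3}\eps$. For the last claim, evaluate an optimal chain for each sequence in the other one and use \eqref{eq:regular}.

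 (2) Compare with the choice $x=y$.

 (3) Add constants to the $\phi_j$ so that $\phi_j=\phi_{j-1}\diamond\zeta_j$ on $I_{R/2}$. Their oscillations remain at most $2R^{3/2}$. As in Lemma \ref{lem:length}(3), a chain attaining $\zeta_{j,k}(x,y)$ with $x,y\in I_{R/3}$ stays in $I_{R/2}$. Hence
 \begin{equation}
 \label{eq:super}
 \phi_k(y)\ge\phi_j(x)+\zeta_{j,k}(x,y)\qquad\text{for $x,y\in I_{R/3}$ and $j<k$}.
 \end{equation}
 Fix $y\in I_{R/4}$. By (2) and \eqref{eq:super}, $\phi_k(y)\ge\phi_0\diamond\zeta_{0,k}(y)$. Conversely, put $x_k=y$ and let $x_{j-1}\in I_R$ be a maximiser for $\phi_{j-1}\diamond\zeta_j(x_j)$. Stop when $j=0$ or $x_j\notin I_{R/2}$. At that index, $\phi_k(y)\le\phi_j(x_j)+\zeta_{j,k}(x_j,y)$. If $x_j\notin I_{R/2}$, the right side is at most $\phi_j(y)+3R^{3/2}-R^2/16$, contradicting \eqref{eq:super} with $x=y$. So $j=0$, and the reverse inequality follows.
\end{proof}

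The next lemma is the key estimate. It says that, near the optimal chain, all tame initial conditions are likely to produce the same spatial increments.

\begin{lemma}
 \label{lem:key}
 Let $\zeta$ have law $\mu^{\otimes n}$, let $g$ be an independent Brownian motion, and let $0<i<n$. Outside an event of probability $\lesssim\eps^{1/2}/(t_i(1-t_i))$, the function $\phi\diamond\zeta_{0,i}-g\diamond\zeta_{0,i}$ is constant on $[z_i-w,z_i+w]$ for every tame $\phi$ and every optimal chain for $Z_g(\zeta)$.
\end{lemma}
\begin{proof}
 By reflection symmetry, it suffices to prove this with ``non-increasing'' in place of ``constant''. Put $t=t_i$ and $\lambda=R^2t^{-1/2}$, and construct $B,b$ as in Proposition \ref{prop:horizon}. Write $\phi_t,g_t,b_t$ for the images of $\phi,g,b$ under $\diamond\,\zeta_{0,i}$, and put $f=\zeta_{i,n}(\cdot,0)$. Then $z=z_i$ maximises $g_t+f$, and $f$ is independent of $(g_t,b_t)$.

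 \emph{Comparison with $b_t$.} Outside a negligible event, $\zeta$, $g$ and $b(x)-b(0)-\lambda x$ are regular. Then, for $y\in I_{R/4}$,
 \[
 b(y+u)+\zeta_{0,i}(y+u,y)-b(0)-\lambda y=\lambda u-u^2/t+O\big(R^{1/3}(R+|u|)\big).
 \]
 This is at least $R^4/5$ at $u=\lambda t/2$, and at most $2R^3$ for $u\le Rt^{1/2}$. So the maximisers for $b_t(y)$ exceed $y+Rt^{1/2}$. By Lemma \ref{lem:det}(2), they lie to the right of the maximisers for $\phi_t(y')$ whenever $y\le y'\le y+t^{1/2}$. The quadrangle inequality then gives $\phi_t(y')-\phi_t(y)\le b_t(y')-b_t(y)$. Thus $\phi_t-b_t$ is non-increasing on $I_{R/4}$, which contains $[z-w,z+w]$. It remains to bound the probability that $b_t-g_t$ is non-constant on $[z-w,z+w]$ for some maximiser $z$ of $g_t+f$. By Proposition \ref{prop:horizon}, we may replace $(g_t,b_t)$ by $(g,b)$ in this event.

 \emph{Reduction to Brownian motions.} Put
 \[
 \sigma=(1-t)^{2/3},\qquad\sigma'=\sigma/R^2,\qquad\tau=\min(\lambda^{-2},\sigma'/2).
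 \]
 Since $\tau\gtrsim t(1-t)$, it is enough to obtain the bound $\lesssim w/\tau$, and we may assume that $2w\le\tau$. By scaling and Lemma \ref{lem:det}(1), we have $|z|\le R\sigma$ outside a negligible event. Now $b-g$ is the running maximum of $B-g$. If it is non-constant on $[z-w,z+w]$, then the following event $A_a$ occurs for some $a\in w\ZZ$ with $|a|\le(R+1)\sigma$: there are $z,v\in[a-2w,a+2w]$ such that
 \[
 g+f\le(g+f)(z)\ \text{ on }[a-\sigma',a+\sigma'],\qquad B-g\le(B-g)(v)\ \text{ on }[a-\tau,v].
 \]
 There are $\lesssim\sigma/w$ values of $a$, so it suffices to show that $\PP(A_a)\lesssim w^2/(\tau\sigma)$.

 The event $A_a$ depends only on the increments of $f,g$ on $[a-\sigma',a+\sigma']$ and those of $B$ on $[a-\tau,a+\tau]$. Let $Q$ be the law under which these are the increments of three independent driftless Brownian motions. The function $f$ is a rescaled copy of the stationary process in Proposition \ref{prop:airy}, at spatial scale $\sigma$, minus the parabola $x^2/(1-t)$. On the window, this parabola has slope $O(R\sigma^{-1/2})$. Thus the parabola and the drift of $B$ both have bounded Cameron--Martin norm on their windows. By Proposition \ref{prop:airy}, the true law has a density with respect to $Q$ which is bounded in every $L^p$. Since $w^2/(\tau\sigma)\ge1/n$, H\"older's inequality reduces our task to proving $Q(A_a)\lesssim w^2/(\tau\sigma)$.

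 \emph{The Brownian estimate.} Normalise $f,g,B$ to vanish at $a$. Outside a $Q$-negligible event, they are bounded in absolute value by $Rw^{1/2}$ on $[a-2w,a+2w]$ and by $R\tau^{1/2}$ on $[a-\tau,a]$. Then $A_a$ implies the three events
 \begin{align*}
 B-2Rw^{1/2}\le g&\le-f+2Rw^{1/2}&&\text{on }[a-\tau,a],\\
 g+f-(g+f)(a-\tau)&\le4R\tau^{1/2}&&\text{on }[a-\sigma',a-\tau],\\
 g+f&\le2Rw^{1/2}&&\text{on }[a,a+\sigma'],
 \end{align*}
 which are independent under $Q$. By the Karlin--McGregor formula, three independent Brownian motions started at consecutive distances $d$ stay ordered for time $\tau$ with probability at most $C(d/\tau^{1/2})^3$; see \cite{Gra99}. So the first event has probability $\lesssim(w/\tau)^{3/2}$. By the reflection principle, the other two have probabilities $\lesssim(\tau/\sigma)^{1/2}$ and $\lesssim(w/\sigma)^{1/2}$. The product of the three bounds is $w^2/(\tau\sigma)$, as required.
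\end{proof}

The functions $\phi_i$ carry no information about additive constants. We shall control these constants by spatial averaging.

\begin{lemma}
 \label{lem:var}
 If $\phi$ is deterministic and tame, then $\Var\big(\int_0^1\phi\diamond\xi_1(y)\,dy\big)\lesssim\eps^{7/6}$.
\end{lemma}
\begin{proof}
 For $y\in[0,1]$, let $V_y$ be the truncation to $[-R\eps^{1/3},R\eps^{1/3}]$ of
 \[
 \max_{|x-y|\le w}\{\phi(x)+\xi_1(x,y)\}-\max_{|x-y|\le w}\{\phi(x)-(x-y)^2/\eps\}.
 \]
 Suppose that $\Lambda\le\log n$. By \eqref{eq:regular} and Lemma \ref{lem:det}(2), $\phi\diamond\xi_1(y)-V_y$ then equals the second maximum, which is deterministic. Also, by the proof of Lemma \ref{lem:length}(3), all geodesics from $[y-w,y+w]\times\{0\}$ to $(y,\eps)$ stay within distance $2w$ of $y$.

 Rescaled exponential LPP can be coupled with $\cL$ so that, almost surely, passage times converge locally uniformly, and geodesics with convergent endpoints converge uniformly along subsequences to geodesics of $\cL$ (\cite[Theorems 1.7, 1.8]{DV21b}; see \cite[Proposition 35]{Bha23}). Define $V_y^N$ in the same way as $V_y$, but in the $N$th prelimit and using only lattice paths which stay within rescaled distance $3w$ of $y$. Then $V^N_y\to V_y$ on $\{\Lambda\le\log n\}$. If $|y-y'|>7w$, then $V^N_y$ and $V^N_{y'}$ use disjoint sets of weights for large $N$, and so are independent. Hence $\Cov(V_y,V_{y'})$ is negligible. For the remaining pairs, the covariance is at most $R^2\eps^{2/3}$. Integrating, the variance is $\lesssim w\eps^{2/3}\lesssim\eps^{7/6}$.
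\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
 \emph{Step 1: Resampling the slabs.} Let $\omega_1,\dots,\omega_n$ be independent uniform variables, independent of $\cF_n$, and put $\cG_i=\cF_i\vee\sigma(\omega_1,\dots,\omega_i)$. Let $\psi_i$ be the restriction of $\phi_{i-1}\diamond\xi_i-\phi_{i-1}\diamond\xi_i(0)$ to $I_{R/2}$. Choose a measurable map $G_i$ such that $G_i(\phi_{i-1},\psi_i,\omega_i)$ is a sample from the conditional law of $\xi_i$ given $(\phi_{i-1},\psi_i)$. Put
 \[
 \xi_i'=G_i(\phi_{i-1},\psi_i,\omega_i)\ \text{ on }\cE_{i-1},\qquad\xi_i'=\xi_i\ \text{ otherwise}.
 \]
 The sample $G_i(\phi_{i-1},\psi_i,\omega_i)$ is a function of $\phi_{i-1}$ and of the pair $(\xi_i,\omega_i)$, which is independent of $\cG_{i-1}$. Its conditional law given $\cG_{i-1}$ is therefore its conditional law given $\phi_{i-1}$, which is $\mu$. Thus each of $\xi_i$ and $\xi'_i$ is $\cG_i$-measurable, is independent of $\cG_{i-1}$, and has law $\mu$. In particular, $\xi'$ has law $\mu^{\otimes n}$.

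 By construction, there is almost surely a number $c_i$ such that
 \begin{equation}
 \label{eq:ci}
 \phi_{i-1}\diamond\xi_i'=\phi_{i-1}\diamond\xi_i+c_i\qquad\text{on }I_{R/2},
 \end{equation}
 and $c_i=0$ off $\cE_{i-1}$. Integrating \eqref{eq:ci} over $[0,1]$ shows that $\EE[c_i\mid\cG_{i-1}]=0$ and, by Lemma \ref{lem:var}, that $\EE c_i^2\lesssim\eps^{7/6}$. With $C_i=c_1+\dots+c_i$, we conclude that $\EE C_n^2\lesssim\eps^{1/6}$. Note also that $|c_i|\le R\eps^{1/3}$ when $\xi$ and $\xi'$ are regular.

 \emph{Step 2: Exchanging the slabs.} Let $g$ be a Brownian motion and let $\xi''$ have law $\mu^{\otimes n}$, with $g,\xi'',\cG_n$ independent. We write $Z=Z_g$ and claim that
 \begin{equation}
 \label{eq:L2}
 \EE\big(Z(\xi)-Z(\xi')\big)^2\lesssim\eps^{1/6}.
 \end{equation}
 Define
 \begin{align*}
 W_i&=Z(\xi_{\le i},\xi''_{>i})-Z(\xi'_{\le i},\xi''_{>i})+C_i,\\
 Y_i&=Z(\xi_{<i},\xi_i,\xi''_{>i})-Z(\xi'_{<i},\xi_i,\xi''_{>i})+C_{i-1},\\
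 \Delta_i&=Z(\xi'_{<i},\xi_i,\xi''_{>i})-Z(\xi'_{<i},\xi'_i,\xi''_{>i})+c_i.
 \end{align*}
 Then $W_0=0$ and $W_i=Y_i+\Delta_i$. Every sequence appearing here has law $\mu^{\otimes n}$, so all of them, and $g$, are regular outside a negligible event. The variable $Y_i$ is obtained from $W_{i-1}$ by replacing $\xi''_i$ with $\xi_i$, so the two have the same law. Further, $W_{i-1}$ is determined by $(\cG_{i-1},g,\xi'')$, and $\Delta_i$ has conditional mean zero given these. Therefore
 \begin{equation}
 \label{eq:exchange}
 \EE W_i^2-\EE W_{i-1}^2=2\,\EE[(Y_i-W_{i-1})\Delta_i]+\EE\Delta_i^2.
 \end{equation}
 By Lemma \ref{lem:det}(1), both $|Y_i-W_{i-1}|$ and $|\Delta_i|$ are at most $2R\eps^{1/3}$ outside a negligible event. We now show that, for $2\le i\le n$,
 \begin{equation}
 \label{eq:pivotal}
 \PP(\Delta_i\ne0)\lesssim\frac{\eps^{1/2}}{t_{i-1}(1-t_{i-1})}.
 \end{equation}

 Put $\zeta=(\xi'_{<i},\xi_i,\xi''_{>i})$ and $\zeta'=(\xi'_{<i},\xi'_i,\xi''_{>i})$. Since $\Delta_i=0$ off $\cE_{i-1}$, we may assume that $\cE_{i-1}$ holds. We may also assume that $g,\zeta,\zeta'$ are regular, and that the conclusion of Lemma \ref{lem:key} holds at the index $i-1$ for both $\zeta$ and $\zeta'$. By \eqref{eq:ci} and Lemma \ref{lem:det}(3), $\phi_{i-1}-\phi_0\diamond\xi'_{0,i-1}$ is constant on $I_{R/4}$. Let $(z_j)$ be an optimal chain for $\zeta$, and put $\hat g=g\diamond\xi'_{0,i-1}$. Lemma \ref{lem:key} with $\phi=\phi_0$ shows that $\hat g-\phi_{i-1}$ equals a constant $\alpha$ on $[z_{i-1}-w,z_{i-1}+w]$. Let $x$ be a maximiser for $\phi_{i-1}\diamond\xi'_i(z_i)$. By parts (1) and (2) of Lemma \ref{lem:det}, $x$ lies in this interval. Hence
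 \[
 \hat g(x)+\xi'_i(x,z_i)=\alpha+\phi_{i-1}\diamond\xi'_i(z_i)=\alpha+c_i+\phi_{i-1}\diamond\xi_i(z_i)\ge c_i+\hat g(z_{i-1})+\xi_i(z_{i-1},z_i).
 \]
 Continuing along $z_i,\dots,z_n$, we get $Z(\zeta')\ge Z(\zeta)+c_i$. The same argument with $\zeta$ and $\zeta'$ interchanged gives $Z(\zeta)\ge Z(\zeta')-c_i$. So $\Delta_i=0$, and \eqref{eq:pivotal} follows.

 Summing \eqref{eq:exchange} over $i$, we obtain $\EE W_n^2\lesssim\eps^{2/3}(1+\eps^{1/2}n\log n)\lesssim\eps^{1/6}$. As $W_n=Z(\xi)-Z(\xi')+C_n$, this proves \eqref{eq:L2}.

 \emph{Step 3: Removing the Brownian initial condition.} Let $M=R^{1/25}$ and $\eta=R^{-2m-2}$, and put
 \[
 \kappa(x)=M\big((|x|\wedge1)+\eta\big)^{1/2}-M\eta^{1/2}.
 \]
 Then $\kappa(0)=0$ and $\int(\kappa')^2\le CmM^2\log R=o(\log n)$. By the Cameron--Martin theorem, the law of $g-\kappa$ has a density with respect to that of $g$ whose $L^2$ norm is $n^{o(1)}$. Combining this with \eqref{eq:L2}, Markov's inequality and the Cauchy--Schwarz inequality gives
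 \begin{equation}
 \label{eq:tilt}
 \PP\big(|Z_{g-\kappa}(\xi)-Z_{g-\kappa}(\xi')|>n^{-1/30}\big)\le n^{-1/20+o(1)}.
 \end{equation}
 On the other hand, for $\zeta\in\{\xi,\xi'\}$ and large $R$, with probability at least $1-\exp(-R^c)$ we have
 \[
 g(x)+\zeta_{0,n}(x,0)-\zeta_{0,n}(0,0)\le M\big((|x|\wedge1)+\eta\big)^{1/2}\qquad\text{for all }x.
 \]
 For $|x|\le1$, this follows from Proposition \ref{prop:airy} and a union bound over $O(m\log R)$ dyadic scales. For $|x|\ge1$, it follows from \eqref{eq:shape} and Gaussian tail bounds for $g$. On this event,
 \[
 0\le Z_{g-\kappa}(\zeta)-\zeta_{0,n}(0,0)\le M\eta^{1/2}\le R^{-m}/2.
 \]
 Together with \eqref{eq:tilt}, this shows that for large $R$,
 \[
 \PP\big(|\cL(0,0;0,1)-\xi'_{0,n}(0,0)|>R^{-m}\big)\le R^{-m}.
 \]
 Finally, on $\cE_n$ we have $\psi_i=\phi_i-\phi_i(0)$ on $I_{R/2}$ for every $i$. On this event, $\xi'_{0,n}(0,0)$ therefore agrees with a measurable function of $(\phi_0,\dots,\phi_n)$ and $(\omega_1,\dots,\omega_n)$. By Fubini's theorem, fixing suitable values of the $\omega_i$ yields the required $\Phi$.
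\end{proof}

\subsection{The spatial increments determine all lengths}
The error in Proposition \ref{prop:core} decays faster than any power of $R$. We can therefore apply it simultaneously to all short steps on a fine mesh.

\begin{proposition}
 \label{prop:point}
 There is a Borel set $\Omega_1$, containing the directed landscape almost surely, with the following property. Let $\cL,\cL'\in\Omega_1$, let $p,p'\in\QQ^2$, and let $V$ be an open set lying strictly later than $p$ and $p'$. If $\cL(p;\cdot)-\cL'(p';\cdot)$ is constant on each horizontal segment in $V$, then $\ell(\pi)=\ell'(\pi)$ for all paths $\pi$ in $V$.
\end{proposition}
\begin{proof}
 Let $P$ be a random point of $\QQ^2$, independent of $\cL$, which takes every value with positive probability. Put $h=\cL(P;\cdot)$. For $\delta\in\{2^{-k}:k\in\NN\}$, call $u=(x,s;y,s+\delta)$ a $\delta$-step if
 \[
 s\in\delta\ZZ,\qquad x,y\in\delta^{10}\ZZ,\qquad|x|,|s|\le\delta^{-1},\qquad|x-y|\le\delta^{2/5}.
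 \]
 There are $O(\delta^{-23})$ such steps. Given one, put $v=\delta^{-2/3}(y-x)$ and $A(z,r)=(x+\delta^{2/3}(z+vr),s+\delta r)$, and define
 \begin{align*}
 \cL^u(z,r;z',r')&=\delta^{-1/3}\cL(A(z,r);A(z',r'))+v^2(r'-r)+2v(z'-z),\\
 h^u(z,r)&=\delta^{-1/3}h(A(z,r))+v^2r+2vz.
 \end{align*}
 Then $\cL^u$ is a directed landscape, $h^u$ is a solution for it, and $\cL(u)=\delta^{1/3}(\cL^u(0,0;0,1)-v^2)$.

 We apply Proposition \ref{prop:core} to $\cL^u$ with $R=\delta^{-3/5}$ and $m=50$. Let $\cF_i$ be generated by $P$ and by $\cL$ up to time $s+\delta t_i$. If $P$ is earlier than time $s$, let $\phi_i$ be the restriction of $h^u(\cdot,t_i)-h^u(0,t_i)$ to $I_R$; otherwise let $\phi_i=0$. Write $\cE(u)$ for the resulting event $\cE_n$. We obtain an estimate $\Phi_u$ for $\cL(u)$. It is a deterministic function of the horizontal increments of $h$ within distance $O(\delta^{1/15})$ of $(x,s)$, and
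 \[
 \PP\big(\cE(u)\cap\{|\cL(u)-\Phi_u|>\delta^2\}\big)\le\delta^{30}.
 \]
 By the Borel--Cantelli lemma, almost surely only finitely many of these events occur.

 Let $K$ be a compact set lying strictly later than $P$. For small $\delta$, the event $\cE(u)$ holds for every $\delta$-step starting in $K$. Indeed, $|v|\le\delta^{-4/15}$, so $|\phi_i|\le C\delta^{-1/3}+2|v|R=O(\delta^{-13/15})$, whereas $R^{3/2}=\delta^{-9/10}$. Also, by Lemma \ref{lem:local}, the relevant maximisers for $h^u$ are displaced by at most $C\delta^{-1/6}+|v|<R/2$. Hence $|\cL(u)-\Phi_u|\le\delta^2$ for all such steps, once $\delta$ is small.

 We also need to round to the mesh. By the H\"older estimate in Proposition \ref{prop:shape}, the symmetries of $\cL$ and the Borel--Cantelli lemma, the following holds almost surely for small $\delta$: moving $x$ and $y$ by at most $\delta^{10}$ changes the value of $\cL$ at any $\delta$-step by at most $\delta^2$. (The rescaled H\"older constants are eventually at most $\delta^{-1}$, which gives an error of $O(\delta^{22/9})$.)

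 Let $\Omega_1$ be a Borel set of full measure on which \eqref{eq:shape} and Proposition \ref{prop:geod} hold, and on which the above conclusions hold for every value of $P$. Take $\cL,\cL',p,p',V$ and $\pi$ as in the statement. We may assume that one of $\ell(\pi),\ell'(\pi)$ is finite, so that $\pi$ is H\"older $1/2$ by Lemma \ref{lem:length}(2). For small $\delta$, each $(\pi(r),r;\pi(r+\delta),r+\delta)$ with $r\in\delta\ZZ$ then rounds to a $\delta$-step $u$, and $\Phi_u$ takes the same value for $(\cL,p)$ and $(\cL',p')$. The sums in Lemma \ref{lem:length}(1) for $\cL$ and $\cL'$ thus differ by $O(\delta^{-1}\delta^2)$. Hence $\ell(\pi)=\ell'(\pi)$.
\end{proof}

\section{Removability of shocks and the proof of Theorem \ref{thm:main}}
\label{sec:all}
Choose a sequence of values of $n$ along which \eqref{eq:slope} holds almost surely for all rational $p$ and all rational rectangles. Let $\Omega_0\subseteq\Omega_1$ be a Borel set of full measure on which this convergence takes place. The rest of the proof of Theorem \ref{thm:main} is deterministic.

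\subsection{The shock set of a solution}
Let $h$ be a solution for $\cL\in\Omega_0$ on $\RR\times J$, and fix $s\in J$. We define the shock set
\[
 \cS_s(h)=\big\{q=(y,t):t\in J,\ t>s,\ \lgam_q(r)<\rgam_q(r)\text{ for all }r\in[s,t)\big\}.
\]
Away from this set, $h$ looks like one of the solutions treated in Section \ref{sec:point}.

\begin{lemma}
 \label{lem:off}
 Let $q=(y,t)\notin\cS_s(h)$, where $t\in J$ and $t>s$. Then there are an open neighbourhood $V$ of $q$ and a point $p\in\QQ^2$ strictly earlier than $V$ such that $h-\cL(p;\cdot)$ is constant on $V$. Further, a path in $V$ is an $h$-geodesic if and only if its interior lies in $\cT(h)$.
\end{lemma}
\begin{proof}
 All $h$-geodesics from $q$ pass through a common point $v$ strictly earlier than $q$. By Lemma \ref{lem:compact}, so do all $h$-geodesics from points $q'$ near $q$. Let $p_0$ be a point earlier than $v$ on an $h$-geodesic from $q$. Every geodesic from $p_0$ to $q$ is an $h$-geodesic, and so passes through $v$. By parts (2) and (3) of Proposition \ref{prop:geod}, so does every geodesic from $p$ to $q'$ when $p$ and $q'$ are close to $p_0$ and $q$. Fix such a rational $p$. Then $h(q')-\cL(p;q')=h(v)-\cL(p;v)$ for all $q'$ in a neighbourhood $V$ of $q$, which we take to lie strictly later than $v$.

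 Now let $\pi\colon[a,b]\to\RR$ be a path contained in $V\cap\cT(h)$. For $r\in(a,b]$, an $h$-geodesic from $(\pi(r),r)$ down to $v$ can be extended at both ends, so it is unique by Proposition \ref{prop:geod}(1). Its position at time $a$ is locally constant in $r$ by Lemma \ref{lem:compact}, and it tends to $\pi(a)$ as $r\downarrow a$ by Lemma \ref{lem:local}. So the $h$-geodesic from $(\pi(b),b)$ passes through $(\pi(a),a)$. Applying this on each interval $[a',b]\subseteq[a,b]$ shows that $\pi$ is an $h$-geodesic. By Lemma \ref{lem:length}(1), the same holds if only the interior of $\pi$ lies in $\cT(h)$. The converse is the definition of $\cT(h)$.
\end{proof}

The next two lemmas show that the shock set is thin. In both proofs, we have a sequence $q_n\in\cS_s(h)$ converging to a point $q=(y,t)$ with $t\in J$ and $t>s$. We write $\lgam_n,\rgam_n$ for the left-most and right-most $h$-geodesics from $q_n$. By Lemma \ref{lem:compact}, after passing to a subsequence, there are $h$-geodesics $\gamma^-,\gamma^+$ from $q$ such that
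\begin{equation}
 \label{eq:arms}
 \text{for each $r\in[s,t)$ and all large $n$,}\qquad\lgam_n=\gamma^-<\gamma^+=\rgam_n\quad\text{on }[s,r].
\end{equation}

\begin{lemma}
 \label{lem:side}
 Every $q=(y,t)$ with $t\in J$ and $t>s$ has a neighbourhood in which $\cS_s(h)$ contains no point $(x,r)\ne q$ with $r\le t$ and $x\ge\rgam_q(r)$. The same holds with $x\le\lgam_q(r)$. In particular, $\cS_s(h)$ meets each horizontal line in a locally finite set.
\end{lemma}
\begin{proof}
 Suppose that points $q_n$ of the first kind converge to $q$. The path $\lgam_n$ is weakly to the right of $\rgam_q$ at the time of $q_n$. By \eqref{eq:arms}, it is eventually strictly to the left of $\rgam_q$ on $[s,r]$, for each $r<t$. So it meets $\rgam_q$ at a time $u_n$, with $u_n\to t$. Since $q_n\ne q$, we have $u_n<t$.

 Choose $m$ with $\lgam_m(s)=\gamma^-(s)$, and then $n$ with $\lgam_n=\gamma^-$ on $[s,u_m]$. Consider the path $\lgam_n|_{[s,u_n]}$, and the concatenation of $\lgam_m|_{[s,u_m]}$ with $\rgam_q|_{[u_m,u_n]}$. These are $h$-geodesics with the same endpoints, and they differ at time $u_m$. They can be extended downwards, and upwards along $\rgam_q$. This contradicts Proposition \ref{prop:geod}(1). The other side is symmetric.
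\end{proof}

\begin{lemma}
 \label{lem:discrete}
 Let $\gamma\colon[a,b]\to\RR$ be any geodesic with $s<a$ and $b\in J$. The times at which $\gamma$ meets $\cS_s(h)$ have no accumulation point in $(a,b)$.
\end{lemma}
\begin{proof}
 Suppose that $q_n=(\gamma(r_n),r_n)\in\cS_s(h)$, where the $r_n$ are distinct and tend to $t\in(a,b)$. By Proposition \ref{prop:geod}(4), $\gamma$ meets one of the paths $\gamma^\pm$ in \eqref{eq:arms} at some time $r\in(a,t)$. By symmetry, assume that it meets $\gamma^+$. For large $n$, the paths $\gamma$ and $\rgam_n$ then agree at times $r$ and $r_n$, and hence on $[r,r_n]$ by Proposition \ref{prop:geod}(1).

 Take three large indices with $r<r_k<r_m<r_n$. Then $\gamma|_{[r,r_n]}$ is an $h$-geodesic. Consider the path $\lgam_m|_{[s,r_m]}$, and the concatenation of $\lgam_k|_{[s,r_k]}$ with $\gamma|_{[r_k,r_m]}$. These are $h$-geodesics between $(\gamma^-(s),s)$ and $q_m$, and they differ because $\lgam_m(r_k)<\rgam_m(r_k)=\gamma(r_k)$. They can be extended downwards, and upwards along $\gamma$ to $q_n$. This contradicts Proposition \ref{prop:geod}(1).
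\end{proof}

For comparison, it was shown in \cite{Bha24} that the times at which a geodesic meets an interface in a fixed direction form a set of dimension zero.

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
 If (c) holds, then the $h$-geodesics and the $h'$-geodesics contained in $U$ are the same, which gives (a).

 Assume (a), and consider a horizontal segment in $U$. Choose an earlier time $s$ at which both solutions are defined, and let $q$ be a point of the segment outside $\cS_s(h)\cup\cS_s(h')$. By Lemma \ref{lem:off}, $q$ has a neighbourhood $V$ on which $h$ and $h'$ agree, up to constants, with $\cL(p;\cdot)$ and $\cL'(p';\cdot)$ for some rational $p,p'$. By the same lemma and (a), these two solutions have the same geodesics in $V$. For a rational rectangle in $V$, Lemma \ref{lem:local} shows that they give the same left side in \eqref{eq:slope} for all large $n$. So the right sides agree, and by continuity $h-h'$ is constant on horizontal segments near $q$. By Lemma \ref{lem:side}, we have excluded only a locally finite set of points $q$ of the segment. As $h-h'$ is continuous, (b) follows.

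 Now assume (b). Since length is additive, it suffices to prove (c) near each point of $U$. By Lemma \ref{lem:local}, each point of $U$ lies in an open rectangle $V\subseteq U$, with bottom time $s$, such that all $h$-geodesics and $h'$-geodesics from $V$ stay in $U$ down to time $s$. Write $\cS=\cS_s(h)$ and $\cS'=\cS_s(h')$. In Steps 1 and 2, $q=(y,t)$ is a point of $U$ with $t>s$.

 \emph{Step 1: Away from the shocks.} Suppose that $q\notin\cS\cup\cS'$. By Lemma \ref{lem:off} and Proposition \ref{prop:point}, $\ell$ and $\ell'$ agree on all paths in an open rectangle around $q$. By (b), on this rectangle $h'-h$ is a function $c$ of time alone. Let $\gamma$ be an $h$-geodesic from $q$ on $[r,t]$, with $t-r$ small. Then
 \begin{equation}
 \label{eq:const}
 h'(q)-h'(\gamma(r),r)\ge\ell'(\gamma)=\ell(\gamma)=h(q)-h(\gamma(r),r).
 \end{equation}
 So $c(t)\ge c(r)$, and by symmetry $c(t)=c(r)$. Thus equality holds in \eqref{eq:const}. We conclude that the sufficiently short $h$-geodesics and $h'$-geodesics from $q$ are the same.

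 \emph{Step 2: The two shock sets agree.} Now let $q$ be arbitrary. Let $\rho,\rho'$ be the right-most $h$-geodesic and $h'$-geodesic from $q$, and let $\rho_j,\rho_j'$ be those from $(y+1/j,t)$. Then $\rho_j\ge\rho$ and $\rho_j'\ge\rho'$. By Lemmas \ref{lem:local} and \ref{lem:side}, there is an $\eta>0$ such that, for large $j$ and during $[t-\eta,t]$, the path $\rho_j$ lies in $U\setminus\cS$ and the path $\rho_j'$ lies in $U\setminus\cS'$. At any common point, Step 1 therefore applies and shows that the two paths agree slightly further down. By continuity, $\rho_j=\rho_j'$ on $[t-\eta,t]$. Letting $j\to\infty$ and using Lemma \ref{lem:compact}, we get $\rho=\rho'$ on $[t-\eta,t]$.

 As $q$ was arbitrary, continuity again shows that the right-most geodesics of $h$ and $h'$ from any point of $V$ agree down to time $s$. The same holds for the left-most ones. Hence $\cS\cap V=\cS'\cap V$.

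 \emph{Step 3: Across the shocks.} By Steps 1 and 2, $\ell$ and $\ell'$ agree on every path in $V\setminus\cS$. Let $\gamma$ be an $\cL$-geodesic in $V$. By Lemma \ref{lem:discrete}, each closed segment of its interior meets $\cS$ finitely often. Additivity and Lemma \ref{lem:length}(1) now give $\ell'(\gamma)=\ell(\gamma)$. In particular, $\cL'\ge\cL$ at the pair of endpoints of $\gamma$.

 Let $\pi$ be any path in $V$. For every sufficiently fine partition, the $\cL$-geodesics between consecutive points of $\pi$ lie in $V$, by Lemma \ref{lem:length}(3). Hence $\ell'(\pi)\ge\ell(\pi)$, and equality follows by symmetry. Finally, \eqref{eq:const} now holds for all $q\in V$, with $t-r$ small locally uniformly in $q$. So $h-h'$ is constant on $V$, and (c) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:meas}]
 Almost surely, $\cT^\theta_\downarrow$ is the union of the interiors of the paths $\Gamma_p^\theta$, $p\in\QQ^2$ \cite[Lemma 22]{Bha23}. By Theorem \ref{thm:main} with $U=\RR^2$, two samples of $\cL$ which are conditionally independent given these paths are almost surely equal. The conditional law of $\cL$ is thus a point mass, which is the first claim. The second claim follows in the same way, by conditioning on $h$ and taking $U=\RR\times J$.
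\end{proof}

\section{The dual landscape}
\label{sec:dual}
\subsection{The formula in Brownian last passage percolation}
Let $B_1,B_2,\dots$ be independent standard Brownian motions. We consider the usual semi-discrete paths, which move to the right along a line, collecting its increments, and jump from line $k$ to line $k+1$. For $j<k$, let $B[x,j\to y,k]$ be the largest weight of a path from $x$ to $y$ across the lines $j+1,\dots,k$. Let $B[x_1,x_2,j\to y,k]$ be the largest total weight of two such paths, from $x_1\le x_2$ to $y$, where the first is on a strictly higher line than the second throughout $(x_2,y)$.

Let $H_0$ be an independent standard Brownian motion with drift $\sqrt n$, and define
\begin{equation}
 \label{eq:pitman}
 H_k(y)=\max_{x\le y}\{H_{k-1}(x)+B_k(y)-B_k(x)\},\qquad\wB_k=H_{k-1}+B_k-H_k.
\end{equation}
By the Brownian Burke theorem \cite{OY01} and induction, the increments of $\wB_1,\dots,\wB_k,H_k$ are those of independent standard Brownian motions, with drifts $0,\dots,0,\sqrt n$.

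\begin{lemma}
 \label{lem:identity}
 For $0\le j<k$ and $x\le y$,
 \[
 \wB[x,j\to y,k]=\sup_{x_1\le x\le x_2\le y}\big\{H_j(x_1)+H_j(x_2)+B[x_1,x_2,j\to y,k]\big\}-H_j(x)-H_k(y).
 \]
\end{lemma}
\begin{proof}
 Fix $a<x$. Put $H^a_j=H_j$, and for $i>j$ define $H_i^a,\wB^a_i$ on $[a,\infty)$ by \eqref{eq:pitman} with the maximum restricted to $[a,y]$. Up to additive constants, $(H^a_{i-1},B_i)\mapsto(\wB^a_i,H^a_i)$ is the Pitman transform based at $a$. Applying this transform to two adjacent lines preserves all single-path and multi-path last passage values from the first line to the last line \cite[Section 4]{DOV22}. Thus these values are the same for the environments
 \[
 (H_j,B_{j+1},\dots,B_k)\qquad\text{and}\qquad(\wB^a_{j+1},\dots,\wB^a_k,H^a_k).
 \]
 Consider two disjoint paths, from $a$ and $x$, to $y$. In the first environment, they leave the first line at points $a\le x_1\le x\le x_2\le y$. Their best total weight is therefore
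 \[
 \max_{a\le x_1\le x\le x_2\le y}\big\{H_j(x_1)+H_j(x_2)+B[x_1,x_2,j\to y,k]\big\}-H_j(a)-H_j(x).
 \]
 In the second environment, the path from $x$ cannot use the last line. The path from $a$ has weight at most the single-path value $H^a_k(y)-H_j(a)$, and it attains this by using only the last line. So the best total weight is $H_k^a(y)-H_j(a)+\wB^a[x,j\to y,k]$. Now equate the two expressions and let $a\to-\infty$, noting that eventually $H_i^a=H_i$ on $[x,y]$ for all $i\le k$.
\end{proof}

\begin{proposition}
 \label{prop:law}
 For each fixed $\theta$, the function $\cD^\theta\cL$ is a directed landscape.
\end{proposition}
\begin{proof}
 The formula \eqref{eq:formula} commutes with translations and, after the corresponding change of $\theta$, with skew maps. We may thus take $\theta=0$. The function $\cL_2$ is continuous \cite[Theorems 1.4, 1.6]{DZ21}, and
 \begin{equation}
 \label{eq:two}
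 \cL_2(x_1,x_2,s;y,t)\le\cL(x_1,s;y,t)+\cL(x_2,s;y,t).
 \end{equation}
 By Lemma \ref{lem:local}, the maximum in \eqref{eq:formula} is therefore attained in a locally bounded set, and $\cD^0\cL$ is continuous. It remains to identify its finite-dimensional distributions at positive times. Recall that $\cB^0(\cdot,0)$ is a Brownian motion of diffusivity $2$, independent of the landscape after time $0$ \cite{RV21,BSS24}.

 Associate to $(x,s)$ the position $s+2xn^{-1/3}$ and the index $\lfloor sn\rfloor$. Let $h_n(x,s)$ be $n^{1/6}$ times the corresponding value of $H$, minus $m_n(x,s)=2sn^{2/3}+2xn^{1/3}$. Define $\cL^n$ and $\cL^n_2$ from $B$, and $\wcL^n$ from $\wB$, by multiplying passage values by $n^{1/6}$ and subtracting the increment of $m_n$ along each path. By \cite[Theorems 1.5, 1.6]{DZ21}, $(\cL^n,\cL^n_2)$ converges in law to $(\cL,\cL_2)$, locally uniformly. Also, $\wcL^n$ has the law of $\cL^n$.

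 By \eqref{eq:pitman}, the pair $(h_n,\cL^n)$ satisfies \eqref{eq:solution}. By Lemma \ref{lem:identity}, $\wcL^n$ is given by the right side of \eqref{eq:formula} with $(h_n,\cL_2^n)$ in place of $(h,\cL_2)$. Here $n$ is large, and passage values are $-\infty$ when no path exists. For each $s\ge0$, the process $h_n(\cdot,s)-h_n(0,s)$ is a driftless Brownian motion of diffusivity $2$, and $h_n(\cdot,0)$ is independent of $(\cL^n,\cL^n_2)$.

 To take limits in these two variational formulas, we need the maximisers to be tight. By \cite[Proposition 4.3]{DV21a}, with probability at least $1-Ce^{-cM^{3/2}}$ we have, for all $u>0$,
 \[
 B[0,0\to u,N]\le2\sqrt{Nu}+\sqrt u\,N^{-1/6}\big(M+C\log^{2/3}(N^{1/3}|\log u|+1)\big).
 \]
 After reversing and rescaling the environment, this shows that $\sup_x\{\cL^n(x,s;y,t)+|x|\}$ is tight as $n\to\infty$, for fixed $y$ and $s<t$. The variable $\sup_x\{h_n(x,s)-h_n(0,s)-|x|/2\}$ is tight as well. Together with the prelimiting version of \eqref{eq:two}, this gives tightness of the maximisers in both formulas. In \eqref{eq:solution}, the tightness is locally uniform in $y$, since the maximisers are monotone in $y$.

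 Consequently, jointly with $(\cL^n,\cL^n_2)$ and at any finite set of positive times $s$, the functions $h_n(\cdot,s)$ converge in law to $\cB^0(\cdot,s)$, locally uniformly. The finite-dimensional distributions of $\wcL^n$ then converge to those of $\cD^0\cL$. They also converge to those of $\cL$, which completes the proof.
\end{proof}

\subsection{Identifying the duality coupling}
\begin{proof}[Proof of Theorem \ref{thm:dual}]
 Put $h=\cB^\theta$ and $\cL^*=\cD^\theta\cL$, which is a directed landscape by Proposition \ref{prop:law}. We first show that, almost surely,
 \begin{equation}
 \label{eq:treeeq}
 \cT^\theta_\uparrow(\cL^*)=\cI^\theta_\uparrow(\cL).
 \end{equation}
 By \eqref{eq:solution} and \eqref{eq:two}, the maximum in \eqref{eq:formula} is at most $2h(y,t)$. Let $\Upsilon$ be an interface for $\cL$, and let $p=(x,s)$ and $q=(y,t)$ be points of its interior with $s<t$. By \cite[Lemma 33]{Bha23}, we have $\lgam_q<\Upsilon<\rgam_q$ on $[s,t)$. These two disjoint $h$-geodesics show that the maximum equals $2h(q)$, so that $\cL^*(p;q)=h(q)-h(p)$. Thus $\cL^*$ is additive along $\Upsilon$, and $\Upsilon$ is a semi-infinite $\cL^*$-geodesic.

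 The interface from $\0$ has direction $\theta$ \cite[Corollary 4.14]{RV21}, and all interfaces coalesce \cite[Theorem 4]{Bha23}. Hence $\cI^\theta_\uparrow(\cL)\subseteq\cT^\theta_\uparrow(\cL^*)$. Conversely, $\cT^\theta_\uparrow(\cL^*)$ is the union of the interiors of the $\theta$-directed $\cL^*$-geodesics from rational points, and these geodesics are unique. An interface starts from every point \cite[Lemma 31]{Bha23}, so each of these geodesics is an interface. This proves \eqref{eq:treeeq}.

 Now let $(\cL,\wcL)$ be any coupling. By \eqref{eq:treeeq}, the first equality in \eqref{eq:duality} says that $\wcL$ and $\cL^*$ have the same upward tree in direction $\theta$. By Theorem \ref{thm:main}, applied to $\cR\wcL$ and $\cR\cL^*$, it therefore holds almost surely if and only if $\wcL=\cD^\theta\cL$ almost surely. Applying this to the coupling $(\cR\wcL,\cR\cL)$ shows that the second equality holds almost surely if and only if $\cL=\cR\cD^\theta\cR\wcL$ almost surely. The coupling of \cite[Theorem 3]{Bha23} satisfies both equalities. Hence $\cD^\theta$ and $\cR\cD^\theta\cR$ are almost surely inverse to each other, and the two conditions are equivalent in every coupling.
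\end{proof}

\end{document}
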